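# Polynomial differential equations with uncomputable entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge14$, the topological entropies of polynomial vector fields with rational coefficients on the sphere $S^d$ are exactly the nonnegative upper semicomputable real numbers. In particular, there is a polynomial differential equation with integer coefficients on a sphere whose entropy is not a computable number. This gives a negative answer, for polynomial flows and their real-analytic time-one maps, to Milnor's question "Is entropy effectively computable?". On $\mathbb R^d$, $d\ge18$, the finite entropies are exactly the nonnegative $\Sigma_2$ numbers.

## 1. Introduction

A real number is $\Pi_1$, or upper semicomputable, if it is the infimum of a computable sequence of rationals. It is $\Sigma_1$ if its negative is $\Pi_1$. It is $\Sigma_2$ if it equals $\sup_n\inf_m a_{n,m}$ for a computable double sequence of rationals.

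Milnor [Mi] asked whether the entropy of an explicit dynamical system can be computed to any given precision. He recalled that it cannot for cellular automata. For smooth systems he observed that the discontinuity of entropy "suggests that computation may be very difficult". Discontinuity, however, does not rule out an algorithm that is given the exact equations.

### Previous results

No algorithm approximates the entropy of cellular automata [HKC], of piecewise affine maps in dimension four [Ko], or of multi-tape Turing machines [DB]. Hochman and Meyerovitch [HM] proved that the entropies of multidimensional shifts of finite type are exactly the nonnegative $\Pi_1$ numbers. There are similar characterizations for cellular automata [Ho, GZ].

Gangloff, Herrera, Rojas and Sablik [GHRS] posed the problem of classifying entropies in this way for general classes of systems. They showed that computable systems have $\Sigma_2$ entropy. They realized all nonnegative $\Sigma_2$ numbers on the Cantor set and all nonnegative $\Sigma_1$ numbers on the interval. Their interval maps are assembled from infinitely many pieces.

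Polynomial differential equations can simulate Turing machines on unbounded domains [GCB]. These simulations can be compactified on a sphere at the cost of an unbounded slowdown [CMP]. Stability problems for polynomial fields were recently proved undecidable [Kor, SLL]. The relation between universality and positive entropy is studied in [BCMPS]. To my knowledge, no finitely described analytic system was known to have uncomputable entropy.

### New results

A *$\mathbb Q$-polynomial field* is a vector field on a Euclidean space whose components are polynomials with rational coefficients. A $\mathbb Q$-polynomial field *on $S^d$* is such a field on $\mathbb R^{d+1}$ that is tangent to the unit sphere. Its entropy is the topological entropy of its time-one map on the sphere.

**Theorem 1.** *Let $d\ge14$. A number $h\ge0$ is the entropy of a $\mathbb Q$-polynomial field on $S^d$ if and only if $h$ is $\Pi_1$.*

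**Corollary 2.** *Let $d\ge 14$.*

1. *Some polynomial field on $S^d$ with integer coefficients has uncomputable entropy.*
2. *From a Turing machine one can compute a $\mathbb Q$-polynomial field on $S^d$ whose entropy is $0$ if the machine halts and greater than $1$ otherwise.*
3. *Deciding whether a $\mathbb Q$-polynomial field on $S^d$ has zero entropy is $\Pi^0_2$-complete.*

For a field $X$ on $\mathbb R^d$, let $h(X)$ be the supremum of the entropies of its compact invariant sets.

**Theorem 3.** *Let $d\ge18$. The finite values of $h(X)$, for $\mathbb Q$-polynomial fields $X$ on $\mathbb R^d$, are exactly the nonnegative $\Sigma_2$ numbers.*

Thus polynomial equations on $\mathbb R^d$ attain the general upper bound of [GHRS]. The dimensions are not optimized. I do not settle the question in low dimensions or for iterated polynomial maps.

### Method

The usual embeddings of machines in smooth dynamics use bump functions. Polynomial approximation introduces errors, and an unbounded memory amplifies them. Slowing the machine down more and more does not help, because entropy is a rate.

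We instead store a stack in a solution of
$$p(z)\,y'=i\,p'(z)\,y+1,\qquad \deg p=2 .$$
When $z$ circles a root of $p$, a bit is pushed or popped. The effect depends only on the homotopy class of the path, so it is *exact* even when the motion of $z$ is only approximately prescribed. A horseshoe moves $z$ through all possible instruction sequences, and one more variable sends the illegal ones to infinity. It remains to design a machine all of whose runs can be controlled, and to compactify without changing the entropy.

The affine coding of stacks is classical [Mo]. Monodromy has also been used as a model of computation by Liu [Li]. Our machine uses Hooper's recursion [Hp], in a form close to that of [COT], and Bennett's undoing of computations [Be]. Producing entropy from free choices of controlled frequency is the idea of [HM].

### Conventions

Logarithms are natural, and a complex coordinate counts as two real ones. We write $K(X)$ for the union of the orbits of $X$ that exist for all real times and are bounded.

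We use the variational principle and Bowen's inequality [Bo1, Theorem 17]: for a factor map $\pi$ from $f$ onto $g$ between compact systems,
$$h(g)\le h(f)\le h(g)+\sup_y h(f,\pi^{-1}y).\tag{1}$$
The fibres have zero entropy if they lie in a bounded interval or a circle and the dynamics preserves their order. Indeed, at each time only $O(1/\varepsilon)$ pairs of consecutive points can be $\varepsilon$-apart, so an $(n,\varepsilon)$-separated subset of a fibre has $O(n/\varepsilon)$ points.

## 2. Stack systems with prescribed entropy

A *$k$-stack system* consists of a finite directed graph, with parallel edges allowed, and a finite alphabet. Each edge carries one rule $a\to b$ per stack, where $a,b$ are finite words. A stack holds an infinite word, with its top on the left. An edge can be used if each stack begins with the corresponding $a$, and it replaces that prefix by $b$.

A *run* is a bi-infinite path together with consistent stack contents at all times. The runs form a compact set, so their paths form a subshift $\Sigma$. No initial condition is imposed.

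### 2.1. Programs

A *program* $M$ is a deterministic machine with two stacks, an initial state $q_0$ and a bottom symbol $\bot$. The state and the two top symbols determine an instruction, which changes the state and replaces these symbols by words. It neither creates nor removes $\bot$, and writes nothing below it. Started from $C_0=(q_0,\bot,\bot)$, the program runs forever through configurations $C_0,C_1,\dots$.

States may be marked *first*, *last*, or both. We require that the times with these marks be exactly the minima and maxima of a finite or infinite family of disjoint, nonadjacent, finite intervals of positive integers. We call these intervals *blocks*, and put
$$\alpha_n=\prod_{\text{blocks }I\subset[1,n-1]}\bigl(1-(2/3)^{|I|}\bigr),\qquad \alpha(M)=\lim_n\alpha_n .$$

**Lemma 4.** *Every $\Pi_1$ number $\alpha\in[0,1]$ equals $\alpha(M)$ for some program $M$.*

*Proof.* Two stacks can carry out any algorithm. To output a block of length $j$, the program prepares a string of the appropriate length and erases it at one symbol per step.

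Let $a_j>0$ be computable rationals decreasing to $\alpha$. Start with $A=1$. In round $j=1,2,\dots$, as long as $A(1-(2/3)^j)\ge a_j$, output a block of length $j$ and multiply $A$ by $1-(2/3)^j$. Each round terminates, and after round $j$ we have $\alpha\le A<a_j/(1-(2/3)^j)$. Hence $A\to\alpha$. ∎

### 2.2. The system $\mathcal S(M,\kappa)$

Fix a program $M$ and an integer $\kappa\ge2$. The system has two *work* stacks and two *counter* stacks. A vertex consists of:

* a state $q$ of $M$;
* a *side*, which designates one counter stack as *own* and the other as *supply*;
* a *mode*: plain, armed or mute;
* a *phase*: up, up′, down or down′.

The counter stacks use the symbols $\bullet$ and $\#$, and *records* $r$. A record consists of a state of $M$, a mode, and one of the phases up′, down. There are five types of edge.

| Type | Phase | Supply | Own | State and work stacks |
|---|---|---|---|---|
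| STEP | up′ → up | pop $\bullet$ | push $\bullet$ | apply an instruction of $M$ |
| TURN | up → down | top must be $\#$ | unchanged | unchanged |
| BACK | down → down′ | push $\bullet$ | pop $\bullet$ | apply the inverse of an instruction |
| CALL | up or down′ → up | $\bullet\to\#r\bullet$ | unchanged | push $\bot$ on both, go to $q_0$ |
| RETURN | down → phase in $r$ | unchanged | $\#r\bullet\to\bullet$ | require $q_0$, pop $\bot$ from both |

The first three types preserve side and mode. CALL and RETURN switch the side after acting on the stacks. The record written by CALL contains the caller's state and mode, and the phase up′ or down according as the caller's phase is up or down′. RETURN installs the state, mode and phase of the record it removes.

Two further rules control the entropy.

**Modes.** CALL also inspects the second symbol of the supply, which must be $\bullet$ or $\#$. In the latter case the call is *tight*. A call is *triggered* if the caller's state is marked last, or if the caller is armed and the call is tight. The new mode is mute if the caller is mute, or if the call is triggered and the caller's state is marked first. Otherwise the new mode is armed for a triggered call and plain for an untriggered one.

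**Free choices.** TURN also inspects the top of the own stack, which must be $\bullet$ or $\#$. If it is $\#$ and the mode is not mute, the edge has $\kappa$ parallel copies.

**Proposition 5.** *The subshift $\Sigma$ of $\mathcal S(M,\kappa)$ is nonempty, and $h(\Sigma)=\frac16\,\alpha(M)\log\kappa$.*

*Proof.* Define the *stage* to be the number of leading $\bullet$'s on the own stack. Define the *budget* to be the stage plus the number of leading $\bullet$'s on the supply. Both may be infinite. STEP, TURN and BACK preserve the budget. A CALL from stage $j$ leads to stage $0$ and budget $j$; we say that the call has budget $j$.

**Step 1: finite calls.** We claim that, in any run, a CALL of finite budget $n$ begins a word of the form
$$
\begin{aligned}
W_n={}&\mathrm{CALL}\ \ W_0\,\mathrm{STEP}\cdots W_{n-1}\,\mathrm{STEP}\ \ \mathrm{TURN}\\
&\mathrm{BACK}\,W_{n-1}\cdots\mathrm{BACK}\,W_0\ \ \mathrm{RETURN}.
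\end{aligned}\tag{2}
$$
This word restores the stacks, state, side and mode. At its stage $j$, in both directions, the state and the work stacks, read down to the topmost $\bot$'s, form $C_j$.

We argue by induction on $n$. The subcalls change only the phase, from up to up′ or from down′ to down. The phases and counters therefore force the order (2). The STEPs run $M$ from $C_0$ to $C_n$. The BACKs produce configurations $C'_{n-1},\dots,C'_0$, each a predecessor under $M$ of the one before, without disturbing the $\bot$'s. Since the run continues, RETURN must then apply. So $C_0'=C_0$, and determinism gives $C'_j=C_j$ for all $j$. This proves the claim.

From (2) we get $|W_n|=4\cdot3^n-1$.

**Step 2: counting free choices.** Call an occurrence of $W_0$ a *leaf*. The free choices occur exactly in the leaves that are not mute. For $n\ge1$, the *chain* of a leaf in $W_n$ is the set $J\subset\{1,\dots,n-1\}$ of budgets of the intermediate calls containing it. Each set $J$ is the chain of $2^{|J|+1}$ leaves. So there are $2\cdot3^{n-1}$ leaves, and the chain of a uniformly random leaf contains each integer independently with probability $2/3$.

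A subcall of budget $j$ is made in configuration $C_j$. It is tight exactly when its caller has budget $j+1$. If $J$ contains a block $[a,b]$, the calls of budgets $b,b-1,\dots,a$ are successively armed or mute, and the last one is mute. So the leaf is mute, whatever the mode of $W_n$.

Conversely, suppose $W_n$ is plain. By induction down the chain, an armed call of budget $j$ satisfies $a<j\le b$ and $[j,b]\subset J$ for some block $[a,b]$. Hence a leaf can be mute only if $J$ contains a block.

Thus $W_n$ has at most $2\cdot3^{n-1}\alpha_n$ free choices, with equality when it is plain.

**Step 3: the lower bound.** Infinitely many integers $j$ are not the maximum of a block. For these $j$, a $W_j$ called directly by a plain call is plain. So a plain $W_j$ lies strictly inside a longer plain call, which lies strictly inside another, and so on. Each of these can be executed from suitable stack contents. By compactness, some run contains a plain $W_j$. Its free choices are arbitrary, so
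$$h(\Sigma)\ge\lim_j\frac{2\cdot3^{j-1}\alpha_j\log\kappa}{4\cdot3^j-1}=\frac{\alpha(M)\log\kappa}6 .$$

**Step 4: the upper bound.** Fix $N\ge1$. A *piece* is a word of one of the following two kinds occurring in a run:

* an *ascent* $W_0\,\mathrm{STEP}\cdots W_{N-1}\,\mathrm{STEP}$ directly after a CALL;
* a *descent* $\mathrm{BACK}\,W_{N-1}\cdots\mathrm{BACK}\,W_0$ directly before a RETURN.

A piece has length $2(3^N-1)$. As in Step 1, its configuration at stage $j$ is $C_j$. For a descent this uses only the final RETURN. Up to free choices, a piece is therefore determined by its kind, side and mode, and by whether its call $W_{N-1}$ is tight. By the count in Step 2, there are at most $24\,\kappa^{3^{N-1}\alpha_N}$ pieces.

We claim that every run is, from some time on, a concatenation of pieces separated by gaps of at most five edges.

For $n\ge N$, the word $W_n$ begins with CALL and an ascent, and ends with a descent and RETURN. Its middle consists of calls $W_j$ with $N\le j<n$, separated by at most three edges. By induction, all gaps inside $W_n$ have length at most five.

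If a run has a CALL of infinite budget, it continues with an ascent and then $W_N\,\mathrm{STEP}\,W_{N+1}\,\mathrm{STEP}\cdots$. The claim follows in this case. Otherwise, read the run from time $0$, skipping each complete call as it begins. There are two cases.

*Only finitely many RETURNs remain.* The descending phases cannot last forever, because the stage at each CALL is finite and decreases. So the run ends with $W_j\,\mathrm{STEP}\,W_{j+1}\,\mathrm{STEP}\cdots$, and the claim holds.

*Infinitely many RETURNs remain.* The budget is constant between consecutive ones. A RETURN from budget $n$ leads to stage $n$. Here $n$ is finite, since otherwise the next CALL would have infinite budget. The new budget is at least $n+1$, because of the $\bullet$ in the rule $\#r\bullet\to\bullet$. So eventually every remaining RETURN leads to a stage greater than $N$. Up to the next one we then see calls $W_j$ with $j\ge N$, each preceded by at most three edges, and finally a descent. The claim holds again.

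By Poincaré recurrence, every invariant measure on $\Sigma$ is carried by the subshift of bi-infinite concatenations of pieces with such gaps. If the graph has $E$ edges, the variational principle gives
$$h(\Sigma)\le\frac{\log\bigl(24(E+1)^5\bigr)+3^{N-1}\alpha_N\log\kappa}{2(3^N-1)} .$$
Let $N\to\infty$. ∎

### 2.3. Elementary systems

A stack system is *elementary* if its alphabet is $\{0,1\}$ and each edge pushes one bit, pops one specified bit, or does nothing.

Any system can be made elementary. Enlarge its alphabet to a power of two; unused symbols do not change $\Sigma$. Encode symbols by binary words of equal length, and replace every edge by a path of exactly $\ell$ elementary edges, for one large $\ell$. The new subshift is a tower of constant height $\ell$ over $\Sigma$, so its entropy is $h(\Sigma)/\ell$.

## 3. Stacks as monodromy

Fix an elementary $k$-stack system with nonempty subshift $\Sigma$. Put
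$$\lambda=e^{-2\pi},\qquad g_b(c)=\lambda c+(1-\lambda)b\qquad(c\in\mathbb C,\ b\in\{0,1\}).$$
To each edge $e$ associate an affine map $G_e$ of $\mathbb C^k$. It applies $g_b$ to coordinate $j$ if $e$ pushes $b$ on stack $j$, and $g_b^{-1}$ if $e$ pops $b$ from stack $j$. It leaves the other coordinates alone.

For a bi-infinite path $\omega$ and $c_0\in\mathbb C^k$, define $c_{n+1}=G_{\omega_n}(c_n)$ for $n\in\mathbb Z$. Consider the compact invariant sets
$$\Omega=\{(\omega,c_0):\|c_n\|_\infty\le2\ \ \forall n\},\qquad
\Omega_0=\{(\omega,c_0):c_n\in[0,1]^k\ \ \forall n\}.$$

**Lemma 6.** *Both $\Omega_0$ and $\Omega$ project onto $\Sigma$, with fibres of zero entropy.*

*Proof.* Encode a stack $s_0s_1\cdots$ by $(1-\lambda)\sum_n s_n\lambda^n\in[0,1]$. Pushing $b$ becomes $g_b$, so every run gives a point of $\Omega_0$.

Suppose $\omega\notin\Sigma$. By compactness, some finite segment of $\omega$ cannot be executed from any stack contents. Symbols not pushed during the segment can be chosen to fit the pops. So there is a first pop that asks for $1-b$ and meets a bit $b$ pushed during the segment. The operations on that stack between this push and this pop cancel. If the coordinate is $c$ before the push, then after the pop it is
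$$g_{1-b}^{-1}g_b(c)=c\pm(e^{2\pi}-1).$$
These two values cannot both have modulus at most $2$. So no point of $\Omega$ lies over $\omega$.

Finally, fix $\omega$ and $n$. In each coordinate, the difference of two orbits over $\omega$ at time $t$ is their initial difference times a factor depending only on $\omega$ and $t$. If they are $\varepsilon$-close at the time in $[0,n]$ when this factor is largest, they are $\varepsilon$-close throughout $[0,n]$. So an $(n,\varepsilon)$-separated subset of the fibre has $O(\varepsilon^{-2k})$ points, independently of $n$. ∎

For $1\le j\le k$ put
$$p_j(z)=(z-2j)(z-2j-1),\qquad P=p_1\cdots p_k,\qquad Z=P^{-1}(0),$$
and consider the equation
$$p_j(z)\,y'=i\,p_j'(z)\,y+1.\tag{$E_j$}$$
Its solutions on the upper half-plane $\mathbb H$ form a complex affine line. Let $\gamma_{j,b}$ be the loop that goes from $i$ through $\mathbb H$ to a point near $2j+b$, makes one small counterclockwise circle about $2j+b$, and returns.

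**Lemma 7.** *There is an affine coordinate on the solutions of $(E_j)$ in which continuation along $\gamma_{j,b}$ is $g_b$, for $b=0,1$. Continuation along $\gamma_{m,b}$, $m\ne j$, is the identity.*

*Proof.* The second statement holds because these loops enclose no singularity of $(E_j)$.

The homogeneous equation has the solution $\exp(i\log p_j)$, which is multiplied by $e^{-2\pi}$ along either loop. So each loop acts by an affine map with multiplier $\lambda$. It suffices to show that their fixed points differ, since we can then place them at $0$ and $1$.

A common fixed point would be a single-valued solution $y$ on $\mathbb C\setminus\{2j,2j+1\}$. The pair $(y,1)$ solves a linear system that is Fuchsian at both roots and at infinity. Hence $y$ has moderate growth at these points and is rational.

If $y$ has a pole of order $m\ge1$ at a root, so does $p_jy'-ip_j'y$, because $-m-i\neq0$. If $y$ is a nonzero polynomial of degree $m$, then $p_jy'-ip_j'y$ has degree $m+1$, because $m-2i\ne0$. Neither case gives the constant $1$, and neither does $y=0$. ∎

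Assign to each edge $e$ a loop $\gamma_e$: take $\gamma_{j,b}$ if $e$ pushes $b$ on stack $j$, its inverse if $e$ pops $b$, and the trivial loop otherwise. Continuation of the solutions of $(E_1),\dots,(E_k)$ along $\gamma_e$ is then exactly $G_e$.

## 4. A polynomial flow for each stack system

### 4.1. A horseshoe with prescribed loops

Since $\mathbb H$ is simply connected, a path in $\mathbb C\setminus Z$ with both ends in $\mathbb H$ has a well-defined class in $\pi_1(\mathbb C\setminus Z,i)$.

**Lemma 8.** *There are disjoint closed rectangles $R_e\subset\mathbb H$, one for each edge, and a polynomial $v$ in the real coordinates of $(\xi,z)\in\mathbb C^2$, with coefficients in $\mathbb Q+i\mathbb Q$, with the following properties. The map $F$ from time $0$ to time $2\pi$ of*
$$\dot z=P(z)\,v(e^{it},z)$$
*is defined on $R=\bigcup_eR_e$ and sends $R$ into $\mathbb H$. Moreover:*

1. *The trajectory of each point of $R_e$ during $[0,2\pi]$ has class $\gamma_e$.*
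2. *The maximal $F$-invariant subset of $R$ lies in $\operatorname{int}R$. The itinerary map conjugates it to the shift on all bi-infinite paths of the graph.*

*Proof.* Choose disjoint unit squares $Q_a\subset\mathbb H$, one for each vertex, and a small $\beta\le1/4$. For each edge $e:a\to a'$ choose a vertical $\beta\times1$ rectangle $R_e\subset Q_a$ and a horizontal $1\times\beta$ rectangle $R_e'\subset Q_{a'}$. Make the $R_e$ disjoint from each other and from the vertical sides of the squares. Make the $R'_e$ disjoint from each other and from the horizontal sides. Take all corners rational and all centres distinct. Let $A_e:R_e\to R_e'$ be the affine bijection with linear part $\operatorname{diag}(1/\beta,\beta)$.

Move the rectangles during $[0,2\pi]$ as follows. First shrink each $R_e$ about its centre. Then translate them one at a time, taking the centre of $R_e$ to that of $R'_e$ along a path of class $\gamma_e$ that avoids $Z$ and all the other centres. Finally expand them onto the $R'_e$. If they are shrunk enough, they remain disjoint and avoid $Z$.

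Make this motion smooth, and stationary near $t=0$ and $t=2\pi$. Using cutoffs, extend its velocity to a smooth periodic field $v_0(t,z)$ that vanishes near $Z$. Approximate $v_0/P$ in $C^1$, on the product of the time circle and a large disc, by a polynomial $v(e^{it},z)$ of the required kind. Then (1) holds, and $F-A_e$ is as $C^1$-small on $R_e$ as we wish.

Property (2) is the usual horseshoe argument. Itineraries are paths, because $F(R_e)$ meets no square other than $Q_{a'}$. In real coordinates $z=(z^1,z^2)$ write $A_e(z)=(A_e^1z^1,A_e^2z^2)$ and $F-A_e=(\epsilon^1,\epsilon^2)$. The orbits with itinerary $\omega$ are the fixed points of the map on $\prod_nR_{\omega_n}$ given by
$$z_n^1\mapsto(A^1_{\omega_n})^{-1}\bigl(z^1_{n+1}-\epsilon^1(z_n)\bigr),\qquad
z^2_{n+1}\mapsto A^2_{\omega_n}z_n^2+\epsilon^2(z_n).$$
Suppose the $C^1$ error is less than $1/10$ and less than the gaps left above. Then this map is a contraction in the supremum norm, with values in the product of the interiors. So each path is the itinerary of exactly one orbit. The itinerary map is a continuous bijection of compact spaces, hence a conjugacy. ∎

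Define a $\mathbb Q$-polynomial field $X_0$ on $\mathbb C^{k+2}$ by
$$
\begin{aligned}
\dot\xi&=i\xi+(|\xi|^2-1)\xi,\\
\dot z&=P(z)\,v(\xi,z),\\
\dot y_j&=\frac{P(z)}{p_j(z)}\,\bigl(i\,p_j'(z)\,y_j+1\bigr)\,v(\xi,z)\qquad(1\le j\le k).
\end{aligned}\tag{3}
$$
Along a trajectory, $y_j$ is the analytic continuation of a solution of $(E_j)$ along $z(t)$.

For $z\in\mathbb H$, let $c(z,y)\in\mathbb C^k$ list the coordinates, from Lemma 7, of the solutions through the points $(z,y_j)$. Then $(z,c)$ is a coordinate system on $\mathbb H\times\mathbb C^k$. The return map to the section $\{\xi=1\}$ is exactly
$$(z,c)\longmapsto\bigl(F(z),G_e(c)\bigr)\qquad(z\in R_e).$$
So $\Omega_0\subset\Omega$ embed as invariant subsets of this section. Their orbits form compact invariant sets $T_0\subset T$, which are their suspensions with roof $2\pi$.

Start from the region $\{1/2<|\xi|<2\}$, and remove the points of the section at which the condition "$z\in\operatorname{int}R$ and $\|c\|_\infty<2$" fails. What remains is an open neighbourhood $O$ of $T_0$. A complete orbit in $O$ has $|\xi|=1$, by the first equation of (3). By Lemma 8(2),
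$$\text{every complete orbit contained in }O\text{ lies in }T.\tag{4}$$

### 4.2. Removing the other bounded orbits

We know nothing about (3) outside $T$. One more variable makes this irrelevant.

**Lemma 9.** *Let $X_0$ be a $\mathbb Q$-polynomial field on $\mathbb R^n$, let $T_0$ be a compact invariant set, and let $O\supset T_0$ be open. There is $V\in\mathbb Q[x_1,\dots,x_n]$ such that, for the field*
$$X:\qquad\dot x=X_0(x),\qquad\dot u=u^2-1+V(x),$$
*the set $K(X)$ is compact. Its projection $L\subset\mathbb R^n$ satisfies $T_0\subset L\subset O$, and the fibres of the projection have zero entropy.*

*Proof.* Choose a finite union $U\supset T_0$ of open rational balls, and $r>0$, such that the closed $r$-neighbourhood $U'$ of $U$ lies in $O$. Choose a rational $\tau>0$ with $\tau\max_{U'}|X_0|<r$. An orbit that is outside $U'$ at time $t$ then stays outside $U$ during $[t,t+\tau]$.

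Let $A=2+2/\tau$. We choose $V$ so that
$$V\ge0\text{ everywhere},\qquad V<1\text{ on }T_0,\qquad V\ge A\text{ outside }U.\tag{5}$$
To do so, take an open ball of rational radius $B$ about the origin containing $U'$. By the Weierstrass theorem, some rational polynomial $g$ has $|g|<1/2$ on $T_0$ and $g^2>A$ on the part of the ball outside $U$. Then $V=g^2+A(|x|^2/B^2)^m$ works for large $m$.

Since $\dot u\ge u^2-1$, a value $u>1$ forces blow-up in the future, and a value $u<-1$ forces blow-up in the past. So $|u|\le1$ on $K(X)$. If $x$ were ever outside $U'$ on such an orbit, then $u$ would increase by at least $(A-1)\tau>2$, which is impossible. Hence $K(X)$ is the maximal invariant subset of $U'\times[-1,1]$. It is compact, and $L\subset O$.

On $T_0$ we have $\dot u\ge0$ at $u=-1$ and $\dot u<0$ at $u=0$. So $T_0\times[-1,0]$ is forward invariant. The intersection of its forward images is invariant and projects onto $T_0$, which gives $T_0\subset L$. The flow preserves the order of $u$ in each fibre, so the fibres have zero entropy. ∎

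**Proposition 10.** *For every elementary $k$-stack system with nonempty subshift $\Sigma$, there is a $\mathbb Q$-polynomial field $X$ on $\mathbb R^{2k+5}$ with the following properties.*

* *The set $K(X)$ is compact, and on it $|\xi|=1$ and $\dot\xi=i\xi$.*
* *The flow on $K(X)$ factors onto the suspension of $\Sigma$ with roof $2\pi$.*
* *The part of $K(X)$ over any subshift $\Sigma'\subset\Sigma$ has entropy $h(\Sigma')/2\pi$. In particular, $h(X)=h(\Sigma)/2\pi$.*

*Proof.* Apply Lemma 9 to (3). By (4), we have $T_0\subset L\subset T$. By Lemma 6, $L$ factors onto the suspension of $\Sigma$ with fibres of zero entropy. Apply (1) to this factor map and to $K(X)\to L$, both restricted over $\Sigma'$. ∎

## 5. Passing to a sphere

To close up the phase space we must slow the flow down, and a time change normally alters entropy. We prevent this by locking the phase of $\xi$ to a second clock of constant speed.

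**Proposition 11.** *Let $X$ be a $\mathbb Q$-polynomial field on $\mathbb R^n=\mathbb C\times\mathbb R^{n-2}$, with first coordinate $\xi$. Suppose that $K=K(X)$ is compact and nonempty, and that $|\xi|=1$ and $\dot\xi=i\xi$ on $K$. Then some $\mathbb Q$-polynomial field on $S^{n+1}$ has entropy $h(X)$.*

*Proof.* Suppose $|x|\le B$ on $K$. Conjugate $X$ by $x\mapsto\delta x$, for a small rational $\delta>0$, and keep the same notation. On $K$ we now have $|\xi|=\delta$ and $|x|\le B\delta<1$.

For $(x,\eta)\in\mathbb R^n\times\mathbb C$ put
$$\phi=1+\operatorname{Im}(\eta\bar\xi),\qquad\rho=|\eta|^2\phi,$$
and define the $\mathbb Q$-polynomial field
$$Y:\qquad\dot x=\rho\,X(x),\qquad\dot\eta=i\eta-\phi\,\langle x,X(x)\rangle\,\eta .$$
It preserves $|x|^2+|\eta|^2$. We restrict it to the unit sphere, where $\phi\ge1/2$.

The points with $\eta=0$ are fixed. Elsewhere, in the coordinates $x$ and $\theta=\arg\eta$, the equations are
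$$\dot x=\rho X(x),\qquad\dot\theta=1,\qquad\rho>0 .$$
If such a point is recurrent in both time directions, then $\int\rho\,dt$ diverges in both directions. Its $x$-coordinate traces a complete bounded orbit of $X$, so $x\in K$. By Poincaré recurrence and the variational principle, the entropy of $Y$ equals its entropy on the compact invariant set $\widetilde K=K\times S^1$.

On $\widetilde K$ put $\psi=\theta-\arg\xi$. Then $\dot\psi=1-\rho$, and
$$\rho=(1-|x|^2)\Bigl(1+\delta\sqrt{1-|x|^2}\,\sin\psi\Bigr)=1+\delta\sin\psi+O(B^2\delta^2).$$
For small $\delta$ we have $\dot\psi<0$ when $\psi\equiv\pi/2$, and $\dot\psi>0$ when $\psi\equiv-\pi/2$, modulo $2\pi$. A real lift of $\psi$ is therefore bounded in forward time. It follows that $\int\rho\,d\mu=1$ for every invariant probability measure $\mu$ on $\widetilde K$.

We now use Abramov's time-change formula [Ab, To]. The map $\mu\mapsto\mu'=\rho\mu/\!\int\rho\,d\mu$ is a bijection between the ergodic measures of $Y$ and those of $Y/\rho$, and
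$$h_\mu(Y)=h_{\mu'}(Y/\rho)\int\rho\,d\mu .$$
So $Y$ and $Y/\rho$ have the same topological entropy on $\widetilde K$. The flow of $Y/\rho$ is an extension of $X|_K$ by orientation-preserving circle homeomorphisms. By (1), its entropy is $h(X)$. ∎

## 6. Proofs of Theorem 1 and Corollary 2

### Realization

Given a program $M$, make $\mathcal S(M,2)$ elementary, with subdivision length $\ell$. Proposition 10, with $k=4$, gives a field on $\mathbb R^{13}$. Adjoin $d-14$ equations $\dot w=-w$, which do not change the dynamics of the bounded orbits. Apply Proposition 11 and multiply the resulting field by $\ell$. By Proposition 5, we obtain a $\mathbb Q$-polynomial field $Y_M$ on $S^d$ with
$$h(Y_M)=\frac{\log2}{12\pi}\,\alpha(M).\tag{6}$$

Let $h\ge0$ be $\Pi_1$. For a large integer $m$, the number $\alpha=12\pi h/(m\log2)$ is $\Pi_1$ and lies in $[0,1]$. Choose $M$ by Lemma 4. Then $mY_M$ has entropy $h$.

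### Necessity

Let $f$ be the time-one map of a $\mathbb Q$-polynomial field on $S^d$. It is analytic and computable. Let $h(f,\varepsilon)$ be the growth rate of minimal $(n,\varepsilon)$-spanning sets.

Binyamini and Novikov [BN] proved Yomdin's conjectured bound on tail entropy, using work of Burguet, Liao and Yang. Together with Bowen's inequality in [Bo2], it gives
$$h(f)\le h(f,\varepsilon)+C(f)\,\frac{\log|\log\varepsilon|}{|\log\varepsilon|}$$
for every analytic self-map of a compact analytic manifold and all small $\varepsilon$.

Take a computable sequence of finite covers $\mathcal U_j$ of the sphere by rational balls of diameter less than $2^{-j}$. Then $h(f,2^{-j})\le h(f,\mathcal U_j)\le h(f)$. So, for suitable integers $C$ and $j_0$,
$$h(f)=\inf_{j\ge j_0}\ \inf_{n\ge1}\Bigl(\frac{\log N_{n,j}}{n}+C\,\frac{\log j}{j}\Bigr),$$
where $N_{n,j}$ is the least cardinality of a subcover of $\bigvee_{t<n}f^{-t}\mathcal U_j$. Whether a given subfamily covers the sphere is semidecidable. Hence $N_{n,j}$ is upper semicomputable uniformly in $n$ and $j$, as in [GHRS, §3]. So $h(f)$ is $\Pi_1$. This proves Theorem 1. ∎

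### The corollary

For (1), realize an uncomputable $\Pi_1$ number and clear denominators. This multiplies the entropy by a positive integer.

For (2) and (3), we check that $Y_M$ can be computed from $M$. The stack system and the rectangles are explicit. Three choices remain.

*The polynomial $v$.* It suffices that $F$ be defined on $R$, that $\|F-A_e\|_{C^1}$ be below an explicit bound, and that the centre of each $R_e$ follow a path of class $\gamma_e$. The class is then constant on $R_e$, because the points of $Z$ are equilibria and no other trajectory meets them. These conditions are semidecidable by numerical integration with error bounds. A parallel search therefore finds $v$.

*The polynomial $V$.* The coordinates $c$ are computable by integrating $(E_j)$. The set $\Omega_0$ is cut out of a computable compact set by a computable sequence of closed conditions. So $\Omega_0$ and $T_0$ are effectively compact: their inclusion in an effectively open set is semidecidable. The set $O$ is effectively open. We can thus find $U$, $r$ and $\tau$ by search. In (5), the condition on $T_0$ is semidecidable, and the other two are decidable by Tarski's theorem. A search finds $V$.

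*The number $\delta$.* It depends only on a bound for $U'\times[-1,1]$.

Now let $M$ simulate a given Turing machine. It outputs no block while that machine runs, and infinitely many blocks of length one if it halts. Then $\alpha(M)$ is $1$ or $0$ respectively. By (6), the field $100\,Y_M$ proves (2).

For (3), let $M$ output one block of length one for each element of a given recursively enumerable set. Then $h(Y_M)=0$ exactly when the set is infinite, which is a $\Pi_2^0$-complete property. Conversely, zero entropy means that for all $j,m$ there is $n$ with $\log N_{n,j}<n/m$. This is a $\Pi_2^0$ condition. ∎

**Remark.** The examples can be made dissipative. Our fields $Y$ preserve $|w|$ on $\mathbb R^{d+1}$. So $Y(w)+(1-|w|^2)w$ points strictly into the ball of radius $2$, and all its nonzero orbits approach the unit sphere. Its entropy on that ball equals the entropy of $Y$ on the sphere.

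## 7. Proof of Theorem 3

### Necessity

Let $K_B$ be the maximal invariant subset of the closed ball of integer radius $B$. Then $h(X)=\sup_Bh(X|_{K_B})$. Cut $X$ off computably outside this ball. Then $K_B$ is an effectively closed invariant set of a computable map on a larger compact ball.

By [GHRS, Theorem A], the entropy of such a system is $\Sigma_2$. The proof there takes a supremum over finite covers of uniformly $\Pi_1$ numbers, and is uniform in $B$. Hence $h(X)$ is $\Sigma_2$ when it is finite.

### Realization

Write $h=\sup_{n\ge0}h_n$, with $h_n\ge0$ uniformly $\Pi_1$. Choose an integer $m$ such that $\alpha^{(n)}=12\pi h_n/(m\log2)\le1$ for all $n$. The proof of Lemma 4 gives a single program $M$ that produces $\alpha^{(n)}$ when started with $1^n\bot$ on its first stack. Proposition 5 and its proof hold for this initial configuration, provided that CALL pushes, and RETURN pops, $1^n\bot$ on that stack.

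We combine all values of $n$ in one system with six stacks. Start from $\mathcal S(M,2)$, keeping only one copy of each free-choice edge. Replace each edge $e$ by a gadget consisting, in order, of:

1. an entry edge;
2. a loop that moves one $\bullet$ from stack 5 to stack 6;
3. an edge requiring $\#$ on top of stack 5;
4. a loop that moves one $\bullet$ from stack 6 to stack 5;
5. an exit edge requiring $\#$ on top of stack 6.

The stack rules of $e$ are applied on exit if $e$ is a RETURN, and on entry otherwise. For a CALL, the first loop also pushes $1$ on the first work stack. For a RETURN, it pops $1$. If $e$ was a free choice, every edge of its gadget is doubled.

Consider a run in which the height of stack 5, meaning pushes minus pops counted from time $0$, is bounded. It cannot stay in one loop forever in either time direction. Each gadget starts with $\#$ on top of stack 6 and restores both new stacks. So stack 5 begins with $\bullet^n\#$ at every entry, with the same finite $n$, and its height has range exactly $n$.

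Let $\Sigma^{(n)}$ be the subshift of these runs. Each gadget has length $2n+3$, and each free choice has $2^{2n+3}$ outcomes. Proposition 5, with $\kappa=2^{2n+3}$, gives
$$h(\Sigma^{(n)})=\tfrac16\,\alpha^{(n)}\log2 .$$

Make the system elementary, with subdivision length $\ell$. Let $X$ be the field on $\mathbb R^{17}$ from Proposition 10. Adjoin one real variable $w$ with the polynomial equation
$$\dot w=\operatorname{Im}\Bigl(\frac{P(z)}{p_5(z)}\,p_5'(z)\,v(\xi,z)\Bigr),$$
and call the resulting field on $\mathbb R^{18}$ $X'$. Away from $Z$, this equation says $\dot w=\frac d{dt}\arg p_5(z)$.

The function $\arg p_5$ has a bounded branch on $\mathbb H$. It gains $2\pi$ along a push loop for stack 5 and loses $2\pi$ along a pop loop. So, along orbits in $K(X)$, the increment of $w$ is $2\pi$ times the increment of the height of stack 5, up to a uniformly bounded error.

Every compact invariant set of $X'$ therefore lies over a finite union of the $\Sigma^{(n)}$. Conversely, take the part of $K(X)$ over $\Sigma^{(n)}$ and start its orbits with $w=0$. The closure of their union is a compact invariant set of $X'$ that projects onto this part. The flow acts on the $w$-fibres by translations, so they have zero entropy. By (1) and Proposition 10,
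$$h(X')=\sup_n\frac{\alpha^{(n)}\log2}{12\pi\ell}=\frac h{m\ell}.$$
Thus $m\ell X'$ has entropy $h$. For $d>18$, adjoin contracting linear equations. ∎
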